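\documentclass[leqno,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{situation}[equation]{Situation}
\newtheorem{remark}[equation]{Remark}
\setlist[enumerate]{label={\rm(\arabic*)}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
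\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\delbar}{\bar\partial}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\BPS}{\mathrm{BPS}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Jisol}{\cJ_{\mathrm{isol}}}
\newcommand{\mumax}{\mu_{\max}}
\newcommand{\hY}{\widehat Y}
\newcommand{\hS}{\widehat S}
\newcommand{\hT}{\widehat T}
\DeclareMathOperator{\Ind}{Ind}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Castelnuovo's bound for the Gopakumar--Vafa invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Doan, Ionel, and Walpuski proved that the BPS invariants $\BPS_{A,g}$ of a closed symplectic $6$--manifold vanish for large $g$, and asked for an effective bound.
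Zhang recently found a quadratic bound for primitive classes.
This article proves, for every Calabi--Yau class $A$, that they vanish unless $g \leq (\omega(A)/\epsilon-1)^2$.
Here $\epsilon>0$ is a Seshadri constant of the diagonal, bounded below in terms of curvature and injectivity radius.
Examples show that this inequality is optimal.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $(X,\omega)$ be a closed symplectic $6$--manifold.
Denote by $\Gamma$ the set of non-zero $A \in H_2(X,\Z)$ with $c_1(A)=0$.
The BPS invariants of Gopakumar and Vafa \cite{GV} are the coefficients in the expansion
\begin{equation}
  \label{Eq_GV}
  \sum_{A\in\Gamma}\sum_{g=0}^\infty \GW_{A,g}\, t^{2g-2}q^A
  =
  \sum_{A\in\Gamma}\sum_{g=0}^\infty \BPS_{A,g}\sum_{k=1}^\infty \frac1k \bigl(2\sin(kt/2)\bigr)^{2g-2}q^{kA}
\end{equation}
of the Gromov--Witten series.
Ionel and Parker \cite{IP} proved that they are integers.
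Doan, Ionel, and Walpuski \cite{DIW} proved that the \textbf{BPS Castelnuovo number}
\begin{equation*}
  \gamma_A \coloneqq \sup\bigl(\{g : \BPS_{A,g}\neq 0\}\cup\{-1\}\bigr)
\end{equation*}
is finite.
Their proof gives no estimate, and \cite[Question 1.6]{DIW} asks whether $\gamma_A$ obeys an effective bound like Castelnuovo's bound for projective curves.

This article answers that question.
The bound involves the following invariant.
Set $Y \coloneqq X\times X$ and denote by $\hY$ the oriented real blow-up of $Y$ along the diagonal $\Delta$.
Its boundary is the sphere bundle $SX = (TX\setminus 0)/\R_+$.
For a form $\beta$ on $X$ set $\beta^\oplus \coloneqq \mathrm{pr}_1^*\beta+\mathrm{pr}_2^*\beta$.

\begin{definition}
  Let $J$ be an almost complex structure on $X$.
  A \textbf{$J$--angular form} is a smooth $1$--form $\alpha$ on $\hY$ whose restriction to $SX$ is invariant under the circle action defined by $J$ and has integral one over every orbit.
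  The \textbf{Seshadri constant of the diagonal} $\epsilon(X,\omega)$ is the supremum of those $\epsilon>0$ for which there are an $\omega$--tamed $J$ and a $J$--angular form $\alpha$ such that $\omega^\oplus+\epsilon\,\rd\alpha$ tames $J\oplus J$ on $Y\setminus\Delta$.
\end{definition}

\begin{theorem}
  \label{Thm_Main}
  Let $(X,\omega)$ be a closed symplectic $6$--manifold and $A\in\Gamma$.
  If $\BPS_{A,g}\neq0$, then $\omega(A) \geq (1+\sqrt g)\,\epsilon(X,\omega)$.
  In particular,
  \begin{equation*}
    \gamma_A \leq \left(\frac{\omega(A)}{\epsilon(X,\omega)}-1\right)^2.
  \end{equation*}
  Moreover, there is a universal constant $c_0>0$ with the following property.
  If $J$ is tamed by $\omega$ and the associated metric has $\mathrm{inj}\geq\rho$, $|\mathrm{Rm}|\leq\rho^{-2}$, and $|\nabla J|\leq\rho^{-1}$, then $\epsilon(X,\omega)\geq c_0\rho^2$.
\end{theorem}

\begin{theorem}
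  \label{Thm_Sharp}
  For every $\delta>0$ there are a closed symplectic $6$--manifold $(X,\omega)$ and an $A\in\Gamma$ such that $\omega(A)\leq(1+\delta)\,\epsilon(X,\omega)$ and
  \begin{equation*}
    \gamma_{kA}=(k-1)^2 \quad\text{for every } k\in\N.
  \end{equation*}
\end{theorem}

Thus quadratic growth occurs on a fixed manifold.
Furthermore, if a continuous function $\Phi$ satisfies $\gamma_A\leq\Phi(\omega(A)/\epsilon(X,\omega))$ for all $(X,\omega)$ and $A$, then $\Phi(k)\geq(k-1)^2$ for every $k\in\N$.

\begin{remark}
  The closest earlier work is due to Zhang \cite{Z1,Z2}.
  He used an angular form along $\Delta$ to bound the genus of every \emph{simple} pseudo-holomorphic curve by $(K\cdot\mathrm{area}-1)^2$, with $K$ depending on the ambient geometry.
  This bounds $\gamma_A$ for \emph{primitive} $A$, because then $\BPS_{A,g}$ counts embedded curves \cite{Zinger,DW}.
  Proposition~\ref{Prop_Reference} and formula \eqref{Eq_Square} below are his estimates, adapted to the present language.
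  The same remarks apply to classes with $c_1(A)>0$, where multiple covers do not occur.
  The new points here are the treatment of all $A\in\Gamma$, with no loss in the constant, and the optimality.
\end{remark}

\begin{remark}
  For projective Calabi--Yau threefolds $\gamma_A$ can be studied through sheaves, by the MNOP correspondence \cite{Pardon}.
  In Picard rank one and degree $n$, the bound $d^2/2n+d/2+1$ is conjectured for classes of degree $d$.
  It is known in some cases \cite{LR,AFKPS}, asymptotically \cite{Liu}, and up to an additive constant \cite{LLPZ}.
  These results are stronger than Theorem~\ref{Thm_Main} for such manifolds, and the present article does not prove that conjecture.
\end{remark}

\begin{remark}
  Suppose that $X$ is K\"ahler and that $[\omega^\oplus]-\epsilon[E]$ is a K\"ahler class on the complex blow-up of $\Delta$, with exceptional divisor $E$.
  The canonical section of $\cO(E)$ and a suitable Chern connection define an angular form, which shows that $\epsilon(X,\omega)\geq\epsilon$.
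  So $\epsilon(X,\omega)$ is at least the classical Seshadri constant along $\Delta$; cf.~\cite{HT}.
  In particular, $\epsilon(X,\omega)\geq1$ if $X\subset\PP^N$ and $[\omega]$ is the hyperplane class.
\end{remark}

A genus bound for simple curves does not by itself bound $\gamma_A$.
The $k$--fold covers of a curve $C$ contribute to $\BPS_{k[C],g}$, typically for $g$ of order $k^2$, and their contribution depends on $J$.
The cluster formalism of \cite{IP,DIW} handles this by deforming $J$ near $C$ until the contribution can be computed.
The deformation creates new curves close to multiples of $C$, near which $J$ has to be deformed again, and so on.
These deformations are not small in $C^1$, so Zhang's constant is not controlled.
Even the loss of a fixed factor at each step would spoil the quadratic bound.

The way out is a condition on curves, \emph{admissibility}, which survives this process with no loss.
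It consists of the genus bound and a slope bound for the linearized Cauchy--Riemann operator on the whole bundle $TX|_C$.
Section~\ref{Sec_Angular} shows that admissibility passes from $C$ to all curves near multiples of $C$, and that an admissible curve can be deformed to a computable one through admissible curves.
Section~\ref{Sec_Proof} combines this with the cluster formalism.
Section~\ref{Sec_Sharp} proves Theorem~\ref{Thm_Sharp} by placing an isolated sphere with normal bundle $\cO(2)\oplus\cO(-4)$ in a closed symplectic manifold.

\section{Angular forms and admissible curves}
\label{Sec_Angular}

\subsection{Definitions and results}

Let $X$ be a closed manifold of dimension at most six, $J$ an almost complex structure, and $\bJ\coloneqq J\oplus J$.
In a chart of $X$ write the points of $Y$ near $\Delta$ as $(x,y)=(x,x+r\vartheta)$ with $|\vartheta|=1$.
Then $(x,r,\vartheta)$ are coordinates on $\hY$.
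Denote by $\hT\to\hY$ the vector bundle whose sections are the vector fields tangent to the boundary.
It agrees with $TY$ in the interior.
Locally, its elements are pairs $(\xi,\eta)$, which stand for $(\xi,\xi+r\eta)\in T_xX\oplus T_yX$.
The formula
\begin{equation}
  \label{Eq_J}
  \bJ(\xi,\eta)=\bigl(J_x\xi,\;J_y\eta+r^{-1}(J_y-J_x)\xi\bigr)
\end{equation}
shows that $\bJ$ extends smoothly to $\hT$.

Set $R\coloneqq r\partial_r=(0,\vartheta)$.
Along $SX$ the complex line $\C R\subset\hT$ is independent of the chart.
As vector fields along $SX$, $R$ vanishes and $\bJ R$ is the generator $\zeta$ of the circle action.

Let $\varpi$ be a closed $2$--form on $X$, let $\alpha$ be $J$--angular, and set
\begin{equation*}
  \Omega\coloneqq\varpi^\oplus+\rd\alpha.
\end{equation*}
The restriction of $\Omega$ to $SX$ descends to the bundle of lines $\PP(TX)$.
Hence $\C R$ lies in the kernel of $\Omega$ on $\hT|_{SX}$.

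\begin{definition}
  \label{Def_Positive}
  The form $\Omega$ is \textbf{positive} at an interior point of $\hY$ if it tames $\bJ$ there.
  It is \textbf{positive} at $p\in SX$ if
  \begin{enumerate}[label={\rm(\alph*)}]
  \item $\Omega(v,\bJ v)>0$ for every $v\in\hT_p\setminus\C R$, and
  \item $\Omega_p(\partial_r,\zeta)>0$.
  \end{enumerate}
\end{definition}

In (b), $\partial_r$ may be replaced by any inward pointing vector.
If $r$ is a boundary defining function, then replacing $\alpha$ by $(1+Tr)\alpha$ does not affect (a) and achieves (b) for $T\gg1$.

\begin{prop}[{cf.~\cite[\S2]{Z1}}]
  \label{Prop_Reference}
  Let $\omega$ be a symplectic form taming $J$ and let $\rho$ be as in Theorem~\ref{Thm_Main}.
  There is a $J$--angular form $\alpha_\rho$, supported within distance $\rho/2$ of $\Delta$ and invariant under the automorphisms of $(X,\omega,J)$, such that $(c_0\rho^2)^{-1}\omega^\oplus+\rd\alpha_\rho$ is positive on all of $\hY$.
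\end{prop}

This proves the last assertion of Theorem~\ref{Thm_Main}.
The remaining results concern the following situation.

\begin{situation}
  \label{Sit}
  Let $(X,\omega)$ be a closed symplectic $6$--manifold and $\cJ$ the space of smooth $\omega$--tamed almost complex structures.
  Fix $0<\epsilon<\epsilon(X,\omega)$.
  Set $\varpi\coloneqq\omega/\epsilon$ and $\ell(A)\coloneqq\omega(A)/\epsilon$.
\end{situation}

\begin{definition}
  \label{Def_Admissible}
  Let $J\in\cJ$ and let $C$ be a connected, embedded $J$--holomorphic curve.
  The pair $(J,C)$ is \textbf{admissible} if
  \begin{enumerate}
  \item $\ell(C)>1+\sqrt{g(C)}$, and
  \item there is a $J$--angular form $\alpha$ such that $\varpi^\oplus+\rd\alpha$ is positive along $SX|_C$.
  \end{enumerate}
\end{definition}

\begin{prop}
  \label{Prop_Initial}
  There is a non-empty open set of $J\in\cJ$ for which every connected, embedded $J$--holomorphic curve is admissible.
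\end{prop}

\begin{theorem}[Heredity]
  \label{Thm_Heredity}
  Let $(J,C)$ be admissible and $\Lambda>0$.
  There are a neighborhood $\cV$ of $J$ and a neighborhood $\cU$ of $C$ in the Hausdorff topology such that the following holds.
  If $J'\in\cV$ and $C'\in\cU$ is a connected, embedded $J'$--holomorphic curve with $\omega(C')\leq\Lambda$, then $(J',C')$ is admissible.
\end{theorem}

Note that $C'$ may represent any multiple of $[C]$ allowed by the bound $\Lambda$.

\begin{definition}
  Let $C$ be a closed, connected Riemann surface with an area form $\vol$.
  Let $L_1,L_2$ be Hermitian holomorphic line bundles with an isomorphism $L_1\otimes L_2\cong K_C$.
  Define anti-linear maps $\fn_i\colon L_{3-i}\to\Lambda^{0,1}T^*C\otimes L_i$ by $\fn_i(s)\cdot s=|s|^2\,\vol$.
  For $\tau>0$ the operator
  \begin{equation*}
    \fd_\tau(s_1,s_2)\coloneqq(\delbar s_1-\tau\fn_1s_2,\;\delbar s_2-\tau\fn_2s_1)
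  \end{equation*}
  on $L_1\oplus L_2$ is a \textbf{model operator of type $(\deg L_1,\deg L_2)$}.
\end{definition}

At every point at which $\fd_\tau s=0$, the $(1,0)$--form $s_1s_2$ satisfies
\begin{equation}
  \label{Eq_Stokes}
  \rd(s_1s_2)=\tau|s|^2\,\vol.
\end{equation}

\begin{theorem}[Admissible Isotopy]
  \label{Thm_Isotopy}
  Let $(J,C)$ be admissible with $[C]\in\Gamma$ and $g\coloneqq g(C)$.
  There is a path $(J_t)_{t\in[0,1]}$ in $\cJ$ with $J_0=J$ such that every $(J_t,C)$ is admissible and the normal Cauchy--Riemann operator of $(J_1,C)$ is a model operator.
  Its type is $(2g-2,0)$ if $g\geq1$ and $(-1,-1)$ if $g=0$.
\end{theorem}

\subsection{Positivity of angular forms}

\begin{lemma}
  \label{Lem_Open}
  Suppose that $\Omega=\varpi^\oplus+\rd\alpha$ is positive on a compact set $K\subset\hY$.
  There are a neighborhood $W$ of $K$ and, for $J'$ close to $J$, $J'$--angular forms $\alpha_{J'}$ such that $\varpi^\oplus+\rd\alpha_{J'}$ is positive on $W$ with respect to $J'$.
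  The form $\alpha_{J'}$ depends continuously on $J'$ and $\alpha_J=\alpha$.
\end{lemma}

\begin{proof}
  The isomorphism $\Psi\coloneqq\frac12(1-JJ')$ of $TX$ satisfies $\Psi J'=J\Psi$.
  Define $\alpha_{J'}$ by adding to $\alpha$ the extension of $\Psi^*(\alpha|_{SX})-\alpha|_{SX}$ given by a fixed collar and cut-off function.

  Positivity is clearly an open condition at interior points, and (a) and (b) are open conditions along $SX$.
  It remains to consider interior points near a point of $K\cap SX$.
  Choose a complex complement of $\C R$ and write $v=v'+zR$ accordingly.
  The contractions of $\Omega$ with $R$ and $\bJ R$ vanish on $\hT|_{SX}$.
  Moreover, $\Omega(R,\bJ R)=r\,\Omega(\partial_r,\zeta)+O(r^2)$.
  Therefore, there are constants $c,c'>0$ with
  \begin{equation*}
    \Omega(v,\bJ v)\geq c|v'|^2+cr|z|^2-c'r|z||v'|.
  \end{equation*}
  The right-hand side is positive for small $r>0$.
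  The constants can be chosen uniformly for $J'$ near $J$.
\end{proof}

\begin{lemma}
  \label{Lem_Add}
  Let $K\subset\hY$ be compact.
  Let $\omega_0$ be a closed $2$--form on $X$ with $\omega_0^\oplus(v,\bJ v)\geq0$ on $\hT|_K$.
  Suppose that {\rm(b)} holds on $K\cap SX$ and that the other inequalities in Definition~\ref{Def_Positive} hold on $K$ for those $v$ with $\omega_0^\oplus(v,\bJ v)=0$.
  Then $\Omega+T\omega_0^\oplus$ is positive on $K$ for $T\gg1$.
\end{lemma}

\begin{proof}
  Adding $T\omega_0^\oplus$ does not affect (b).
  By linear algebra, for every $p\in K$ there is a $T$ which achieves positivity at $p$.
  By Lemma~\ref{Lem_Open}, it does so near $p$.
  Positivity at a point of $K$ persists as $T$ increases, and $K$ is compact.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_Reference}]
  Rescale so that $\rho=1$.
  Below, $c$ denotes universal constants and $|v|$ is the norm in the product metric; that is: $|v|^2=\omega^\oplus(v,\bJ v)$.
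  Set $s\coloneqq\exp_x^{-1}y$, $r\coloneqq|s|$, and $\sigma\coloneqq s/r$.
  These are smooth on $\{r<1\}\subset\hY$.
  The Hermitian connection $\widetilde\nabla\coloneqq\nabla-\frac12J\nabla J$ has curvature $F$ with $|F|\leq c$.
  Pull it back by the first projection and write
  \begin{equation*}
    r^{-1}\widetilde\nabla_vs=z(v)\sigma+w(v)
    \quad\text{with}\quad z(v)\in\C \text{ and } w(v)\perp\C\sigma.
  \end{equation*}
  Set $\theta\coloneqq\langle\widetilde\nabla\sigma,J\sigma\rangle$.
  Then $\rd r/r=\operatorname{Re}z$, $\theta=\operatorname{Im}z$, and
  \begin{equation*}
    \rd\theta(v,v')=2\langle Jw(v),w(v')\rangle+\langle F(v,v')\sigma,J\sigma\rangle.
  \end{equation*}

  Denote by $P$ parallel transport from $y$ to $x$.
  For $r\leq\frac12$ and $v=(v_1,v_2)$, Jacobi field estimates give $|\widetilde\nabla_vs-(Pv_2-v_1)|\leq cr|v|$.
  Since also $|PJ-JP|\leq cr$,
  \begin{equation*}
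    |z(\bJ v)-iz(v)|+|w(\bJ v)-Jw(v)|\leq c|v|.
  \end{equation*}
  Therefore,
  \begin{equation*}
    \rd\theta(v,\bJ v)\geq|w(v)|^2-c|v|^2
    \quad\text{and}\quad
    (r^{-1}\rd r\wedge\theta)(v,\bJ v)\geq\tfrac12|z(v)|^2-c|v|^2.
  \end{equation*}
  Fix a smooth function $\chi$ with $\chi(r)=1+r$ for $r\leq\frac14$ and $\chi(r)=0$ for $r\geq\frac12$.
  The form $\alpha_1\coloneqq\chi(r)\theta/2\pi$ is angular.
  For $r\geq\frac14$ it satisfies $|\rd\alpha_1|\leq c$.
  For $0<r\leq\frac14$,
  \begin{equation*}
    2\pi\,\rd\alpha_1(v,\bJ v)\geq|w(v)|^2+\tfrac r2|z(v)|^2-c|v|^2.
  \end{equation*}
  This gives positivity in the interior if $c_0$ is small.
  Letting $r\to0$ gives (a).
  Taking $v=R$, dividing by $r$, and letting $r\to0$ gives (b).
\end{proof}

\subsection{The genus of admissible curves}

Let $C$ be a connected, embedded $J$--holomorphic curve of genus $g$ and set $\ell\coloneqq\ell(C)$.
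Denote by $\hS\subset\hY$ the closure of $(C\times C)\setminus\Delta$.
Its boundary is the circle bundle $SC\to C$, with the opposite of its usual orientation.
The restriction of an angular form $\alpha$ to $SC$ is a connection form, so $\rd\alpha$ descends to a form on $C$ with integral $2g-2$.
Since $\Omega^2=(\varpi^\oplus)^2+\rd\bigl(\alpha\wedge(2\varpi^\oplus+\rd\alpha)\bigr)$, Stokes' theorem gives
\begin{equation}
  \label{Eq_Square}
  \int_{\hS}\Omega^2=2\ell^2-4\ell-(2g-2)=2\bigl((\ell-1)^2-g\bigr);
\end{equation}
cf.~\cite[\S3]{Z1}.
The square of a $2$--form which tames a complex structure on $\R^4$ is positive.
Hence the integrand is positive at the interior points at which $\Omega$ is positive.

\begin{proof}[Proof of Proposition~\ref{Prop_Initial}]
  Choose $\epsilon'>\epsilon$, $J\in\cJ$, and $\alpha'$ such that $\omega^\oplus/\epsilon'+\rd\alpha'$ tames $\bJ$ on $Y\setminus\Delta$.
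  By continuity, it satisfies (a) and (b) with non-strict inequalities.
  Set $\alpha\coloneqq(1-\kappa)\alpha'+\kappa\alpha_\rho$.
  For small $\kappa>0$ the form $\Omega=\varpi^\oplus+\rd\alpha$ is positive on all of $\hY$ by Proposition~\ref{Prop_Reference}.
  By Lemma~\ref{Lem_Open}, such a form exists for every nearby $J$.

  For these $J$, every curve satisfies Definition~\ref{Def_Admissible}~(2) and, by \eqref{Eq_Square}, $g<(\ell-1)^2$.
  If $g\geq1$, then this implies $\ell>1+\sqrt g$, because $\ell>0$.
  If $g=0$, then integrating (a) over $SC/S^1=C$ gives $2\ell-2>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_Heredity}]
  Let $(J_n,C_n)$ be a sequence of connected, embedded curves with $\omega(C_n)\leq\Lambda$, $J_n\to J$, and $C_n\to C$ in the Hausdorff topology.
  It suffices to find a subsequence of admissible pairs.
  By the compactness theorem for cycles \cite[\S2.1]{DIW}, after passing to a subsequence, there is a $k\in\N$ such that $C_n\to kC$ as currents, with bounded mass, and $[C_n]=k[C]$.

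  Let $\alpha$ be as in Definition~\ref{Def_Admissible}~(2).
  Apply Lemma~\ref{Lem_Open} with $K=SX|_C$ and set $\Omega_n\coloneqq\varpi^\oplus+\rd\alpha_{J_n}$.
  For $n\gg1$, $SX|_{C_n}\subset W$; hence, $(J_n,C_n)$ satisfies Definition~\ref{Def_Admissible}~(2).

  By \eqref{Eq_Square} and Definition~\ref{Def_Admissible}~(1), $\int_{\hS}\Omega^2>0$.
  Choose $\chi\in C^\infty(Y,[0,1])$, equal to one near the diagonal of $C\times C$, with support so small that its preimage in $\hY$ lies in $W$ and
  \begin{equation*}
    \int_{\hS}(1-\chi)\,\Omega^2>0.
  \end{equation*}
  The form $\chi\,\Omega_n^2$ is non-negative on $C_n\times C_n$.
  In a neighborhood of $C\times C$ in $Y$ the forms $(1-\chi)\,\Omega_n^2$ are smooth and converge uniformly to $(1-\chi)\,\Omega^2$.
  Since $C_n\times C_n\to k^2\,C\times C$ as currents, \eqref{Eq_Square} gives
  \begin{equation*}
    2\bigl((k\ell-1)^2-g(C_n)\bigr)
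    \geq\int_{C_n\times C_n}(1-\chi)\,\Omega_n^2
    \longrightarrow k^2\int_{\hS}(1-\chi)\,\Omega^2>0.
  \end{equation*}
  As $k\ell>1$, this proves $\ell(C_n)>1+\sqrt{g(C_n)}$ for $n\gg1$.
\end{proof}

\subsection{Proof of the admissible isotopy theorem}

Set $V\coloneqq TX|_C$.
A real Cauchy--Riemann operator $D$ on $V$ determines an almost complex structure $J_D$ on the total space.
It is standard on the fibers, the projection is holomorphic, and the graph of a section $s$ is holomorphic exactly where $Ds=0$.
The structure $J_D$ is invariant under real scaling and is an affine function of $D$.

The linearization $D_J$ of the Cauchy--Riemann equation at $C$ is such an operator.
In coordinates, with $j\coloneqq J|_{TC}$,
\begin{equation}
  \label{Eq_D}
  2(D_Js)(\xi)=\partial_\xi s+J\partial_{j\xi}s+(\partial_sJ)j\xi.
\end{equation}
It restricts to the Dolbeault operator on $TC$ and induces the normal operator on $NC$.
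Over $SX|_C$, the vectors $(\xi,\eta)\in\hT$ with $\xi\in TC$ form the bundle $T(V\setminus0)/\R_+$.
By \eqref{Eq_J} and \eqref{Eq_D}, $\bJ$ restricts to $J_{D_J}$ on this bundle.

\begin{definition}
  Denote by $f$ the class of a fiber of $\PP(V)\to C$.
  The operator $D$ is \textbf{$\ell$--bounded} if $c_1(\cO(1))+2\ell f$ is represented by a $2$--form $\Theta$ whose pull-back to $V\setminus0$ satisfies $\Theta(v,J_Dv)>0$ for every $v\notin\C R$.
\end{definition}

\begin{lemma}
  \label{Lem_Linear}
  Definition~\ref{Def_Admissible}~{\rm(2)} holds if and only if $D_J$ is $\ell(C)$--bounded.
\end{lemma}

\begin{proof}
  The representatives of $c_1(\cO(1))+2\ell(C)f$ are precisely the forms $\rd\alpha+2\varpi|_C$ with $\alpha$ a connection form on $SX|_C\to\PP(V)$.
  The forward implication follows by restriction.

  Conversely, extend such an $\alpha$ to an angular form which satisfies (b).
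  Let $\psi\in C^\infty(X)$ agree with the squared distance to $C$ near $C$, and set $\beta\coloneqq-\rd\psi\circ J$.
  Along $C$, $\rd\beta(\xi,J\xi)\geq0$ with equality exactly for $\xi\in TC$.
  By Lemma~\ref{Lem_Add} with $\omega_0=\rd\beta$, the angular form $\alpha+T\beta^\oplus$ has the desired property for $T\gg1$.
\end{proof}

Denote by $\mumax$ the maximal slope of a non-zero holomorphic subbundle.

\begin{lemma}
  \label{Lem_Bounded}
  \begin{enumerate}
  \item Being $\ell$--bounded is an open condition on $D$.
  \item If $D=\delbar+\fn$ is $\ell$--bounded, with $\delbar$ complex linear and $\fn$ anti-linear, then so is $\delbar+\tau\fn$ for every $\tau\in[0,1]$.
  \item A complex linear operator $\delbar$ is $\ell$--bounded if and only if $\mumax(V,\delbar)<2\ell$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  (1) follows from the compactness of $SX|_C$.

  Multiplication by $i$ acts trivially on $\PP(V)$ and conjugates $\delbar+\fn$ to $\delbar-\fn$.
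  Hence a form $\Theta$ which works for the former also works for the latter.
  Since $\Theta(v,J_{\delbar+\tau\fn}v)$ is affine in $\tau$, (2) follows.

  In the situation of (3), the condition says that $\Theta$ tames the complex structure of the projective manifold $\PP(V)$.
  The classes of taming forms make up an open set which contains the K\"ahler cone and is contained in the nef cone.
  As $H^2(\PP(V),\R)$ is spanned by divisors, this set is the ample cone.
  By Hartshorne's criterion \cite[Theorem 6.4.15]{Laz}, $c_1(\cO(1))+2\ell f$ is ample if and only if $\mumax<2\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_Isotopy}]
  Set $\ell\coloneqq\ell(C)>1$.
  Denote by $\mathcal D$ the affine space of real Cauchy--Riemann operators on $V$ which agree with $D_J$ on $TC$.
  Every path in $\mathcal D$ starting at $D_J$ is of the form $(D_{J_t})$ with $J_t\in\cJ$, $J_0=J$, and $J_t=J$ along $C$.
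  Indeed, by \eqref{Eq_D}, this only prescribes part of the normal derivative of $J_t-J$, and cutting off in a thin tube keeps $J_t$ tamed.
  Condition (1) of Definition~\ref{Def_Admissible} does not change along such a path.
  By Lemma~\ref{Lem_Linear}, it remains to find a path of $\ell$--bounded operators in $\mathcal D$ from $D_J$ to an operator which induces a model operator on $NC$.

  By Lemma~\ref{Lem_Bounded}, $D_J$ can be joined to its complex linear part $\delbar_0\in\mathcal D$, and $\mumax(V,\delbar_0)<2\ell$.

  Next, construct a holomorphic bundle $V_1\supset TC$ as follows.
  If $g=0$, then set $V_1\coloneqq TC\oplus\cO(-1)\oplus\cO(-1)$.
  If $g\geq1$, then choose holomorphic $1$--forms $\psi_1,\psi_2$ without common zeros and embed $TC$ in $V_1\coloneqq\cO^3$ by $(\psi_1,\psi_2,0)$; the quotient is $K_C\oplus\cO$.
  In either case $\mumax(V_1)\leq2<2\ell$.
  Since $c_1(C)=0$ in $X$, both $V/TC$ and $V_1/TC$ have rank two and degree $2g-2$.
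  Hence there is a smooth isomorphism $V\cong V_1$ which is the identity on $TC$.
  It defines a complex linear $\delbar_1\in\mathcal D$.

  The operators $\delbar_z\coloneqq(1-z)\delbar_0+z\delbar_1$ define a holomorphic family of bundles $V_z$ of rank three and degree zero over $z\in\C$.
  We have $\mumax(V_z)\geq2\ell$ if and only if, for $i=1$ or $i=2$, a line bundle of degree $\lceil2i\ell\rceil$ maps non-trivially to $\Lambda^iV_z$.
  By the semicontinuity theorem and the proper mapping theorem applied to $\mathrm{Pic}^{\lceil2i\ell\rceil}(C)\times\C\to\C$, these $z$ form a closed analytic subset of $\C$.
  It contains neither $0$ nor $1$, and so it is discrete.
  A path in its complement joins $\delbar_0$ to $\delbar_1$ through $\ell$--bounded operators.

  Finally, lift the anti-linear part of a model operator on $V_1/TC$ to an anti-linear map $\fn$ on $V$ which vanishes on $TC$.
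  By Lemma~\ref{Lem_Bounded}~(1), $\delbar_1+\tau\fn$ is $\ell$--bounded for all small $\tau\geq0$.
\end{proof}

\section{The proof of the Castelnuovo bound}
\label{Sec_Proof}

Throughout this section, assume Situation~\ref{Sit} and fix $\Lambda>0$.
A subscript $\Lambda$ indicates that a series is truncated to the classes with $\omega(A)\leq\Lambda$.
Set $Q\coloneqq e^{it}$.
The \textbf{degree} of a rational function of $Q$ is its order of growth as $Q\to\infty$, with $\deg0=-\infty$.
For example, $(2\sin(kt/2))^2=2-Q^k-Q^{-k}$ has degree $k$.
Set
\begin{equation*}
  \phi(A)\coloneqq\ell(A)^2-2\ell(A).
\end{equation*}
This function is superadditive on the classes of positive area.

\begin{definition}
  Denote by $\cG$ the $\Q$--vector space of those $\Lambda$--truncated series $\sum_AF_A(t)\,q^A$ for which every $F_A$ is the expansion at $t=0$ of a rational function of $Q$ of degree at most $\phi(A)$.
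\end{definition}

The goal is to prove that $\GW_\Lambda\in\cG$.

\subsection{Contributions of model curves}

An embedded curve $C$ of index zero is \textbf{super-rigid} if the pull-back of its normal operator by every non-constant holomorphic map $\pi\colon\Sigma\to C$ from a connected nodal curve is injective.
The cokernels then form an orbibundle over the moduli space of stable maps to $C$.
The Gromov--Witten contribution $\GW(C,J)$ of the covers of $C$ is the generating series of the integrals of its Euler class over the virtual class \cite[Theorem 1.2]{Zinger}; see also \cite[\S3.4]{DIW}.

For a partition $\lambda$ denote by $h(\square)$ the hook length of a box and by $c(\lambda)$ the total content.
The following extends the computation for elementary clusters in \cite[\S3]{IP}, which has $L_1=L_2$.
The vanishing argument goes back to Lee and Parker \cite{LP}.

\begin{prop}
  \label{Prop_Model}
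  Let $C$ be an embedded $J$--holomorphic curve of genus $g$ whose normal operator is a model operator of type $(k_1,k_2)$.
  Set $m\coloneqq(k_1-k_2)/2$.
  Then $C$ is super-rigid and $\GW(C,J)=\log\bigl(1+\sum_{k\geq1}Z_k\,q^{k[C]}\bigr)$ with
  \begin{equation}
    \label{Eq_Z}
    Z_k\coloneqq(-1)^{km}\sum_{\lambda\vdash k}Q^{mc(\lambda)}\prod_{\square\in\lambda}\bigl(2\sin(h(\square)t/2)\bigr)^{2g-2}.
  \end{equation}
\end{prop}

\begin{proof}
  Let $\pi^*\fd_\tau s=0$.
  Integrating \eqref{Eq_Stokes} shows that $s$ vanishes on every component of $\Sigma$ on which $\pi$ is non-constant.
  On the other components $s$ is constant.
  Since $\Sigma$ is connected, $s=0$.

  Denote by $\mathcal E$ the cokernel orbibundle, by $2b$ its real rank, and by $\Ind L_i$ the index of the family $\pi^*\delbar_{L_i}$.
  The operator $\fd_\tau$ is complex linear with respect to the complex structure $(i,-i)$ on $L_1\oplus L_2$.
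  Letting $\tau\to0$ shows that $\mathcal E$ is a complex orbibundle which represents $-\Ind L_1-\overline{\Ind L_2}$ in $K$--theory.
  The orientation used in Gromov--Witten theory is induced by the complex structure $(i,i)$ at $\tau=0$.
  Therefore,
  \begin{equation*}
    e(\mathcal E)=(-1)^{\operatorname{rk}\Ind L_2}\,c_b\bigl(-\Ind L_1-\overline{\Ind L_2}\bigr).
  \end{equation*}
  This is the component of degree $2b$ of the equivariant Euler class of $-\Ind L_1-\Ind L_2$ for the circle action with weights $(1,-1)$.
  The virtual dimension is $2b$.
  Hence $\GW(C,J)$ is the connected local Gromov--Witten series of $L_1\oplus L_2$ for the anti-diagonal action.
  Bryan and Pandharipande \cite[\S7]{BP} computed its exponential.
  For $k_1+k_2=2g-2$ their formula is \eqref{Eq_Z}.
\end{proof}

Denote by $a(\lambda)$ and $b(\lambda)$ the numbers of pairs of boxes in the same row and in the same column respectively.
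Then $a(\lambda)+b(\lambda)\leq\binom k2$, $c(\lambda)=a(\lambda)-b(\lambda)$, and $\sum_\square h(\square)=k+a(\lambda)+b(\lambda)$.
Therefore, the term of \eqref{Eq_Z} indexed by $\lambda$ has leading coefficient $\pm1$ and degree
\begin{equation}
  \label{Eq_Degree}
  k(g-1)+k_1a(\lambda)+k_2b(\lambda).
\end{equation}

\begin{lemma}
  \label{Lem_ModelBound}
  In the situation of Proposition~\ref{Prop_Model}, suppose that $g-1\leq\phi([C])$.
  Suppose also that $k_1,k_2\geq0$, or that $(k_1,k_2)=(-1,-1)$.
  Then $\GW_\Lambda(C,J)\in\cG$.
\end{lemma}

\begin{proof}
  Set $A\coloneqq[C]$.
  In the first case, $k_1,k_2\leq2g-2$ and \eqref{Eq_Degree} gives $\deg Z_k\leq k^2(g-1)\leq k^2\phi(A)\leq\phi(kA)$.
  In the second case, $\deg Z_k\leq-k\leq k\phi(A)\leq\phi(kA)$.
  Since $\phi$ is superadditive, the logarithm satisfies the same bounds.
\end{proof}

\subsection{Cluster formalism}

This subsection collects the results of \cite{IP,DIW} which are needed.
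Denote by $\Jisol$ the set of $J\in\cJ$ for which every simple $J$--holomorphic map has non-negative index, and those of index zero are embeddings, have pairwise disjoint images, and form a discrete moduli space.
Denote by $\cJ_*\subset\Jisol$ the subset for which they are also unobstructed.
It is dense in $\cJ$.
For $J\in\Jisol$ every stable map representing a class in $\Gamma$ covers an embedded curve of index zero.
Denote by $\cM_{A,g}$ the universal moduli space of connected, embedded curves of class $A\in\Gamma$ and genus $g$, and by $\pi\colon\cM_{A,g}\to\cJ$ the projection.

In the following, only curves of area at most $\Lambda$ are considered.
A \textbf{cluster} $(\cU,J,C)$ consists of a Hausdorff open set $\cU$ of compact subsets of $X$, a $J\in\cJ$, and a connected, embedded $J$--holomorphic curve $C\in\cU$ of index zero, its \textbf{core}.
It is required that no $J$--holomorphic curve lies in $\partial\cU$, that those in $\cU$ represent multiples of $[C]$, and that $C$ is the only one of them representing $[C]$.
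The stable maps with image in $\cU$ then have a Gromov--Witten contribution $\GW_\Lambda(\cU,J)$.

\begin{prop}[{\cite[\S3.2, \S3.4]{DIW}}]
  \label{Prop_Clusters}
  \begin{enumerate}
  \item
    Let $C$ be a connected, embedded $J$--holomorphic curve of index zero.
    If $J\in\Jisol$, or if $C$ is super-rigid, then there are arbitrarily small balls $\cU$ about $C$ for which $(\cU,J,C)$ is a cluster.
    In the super-rigid case, $\GW_\Lambda(\cU,J)=\GW_\Lambda(C,J)$ for small $\cU$.
  \item
    Let $(\cU,J,C)$ be a cluster and let $J'$ be close to $J$.
    Then no $J'$--holomorphic curve lies in $\partial\cU$, and $\GW_\Lambda(\cU,J')=\GW_\Lambda(\cU,J)$.
    The $J'$--holomorphic curves in $\cU$ represent multiples of $[C]$, and those representing $[C]$ are close to $(J,C)$ in $\cM_{[C],g(C)}$.
    If $C$ is unobstructed, then there is exactly one of the latter, say $C'$, and $(\cU,J',C')$ is a cluster.
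  \item
    Let $J\in\Jisol$.
    Every open and closed set of connected $J$--holomorphic cycles with class in $\Gamma$, which is defined by a condition on their supports, is partitioned by finitely many clusters.
    Its contribution is the sum of theirs.
  \end{enumerate}
\end{prop}

Denote by $\cW\subset\cM_{A,g}$ the set of obstructed curves.
Denote by $\cF\subset\cW$ the open subset on which the kernel is one-dimensional and $\pi|_{\cW}$ is an immersion.
It is called $\cW^1\setminus\mathcal A$ in \cite{IP,DIW}.

\begin{prop}[{\cite[\S\S5--6]{IP}; see also \cite[\S3.3]{DIW}}]
  \label{Prop_Walls}
  \begin{enumerate}
  \item
    $\cM_{A,g}$ is a manifold, and $\pi$ is a local diffeomorphism outside of $\cW$.
    The set $\cF$ is a hypersurface and $\cW\setminus\cF$ has codimension at least two.
  \item
    If a path $(J_t)$ is transverse to $\pi$ at $p\in\cF$, then the moduli space over this path is, near $p$, an arc which crosses $\cF$ transversely and on which $t$ has a non-degenerate extremum at $p$.
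  \item
    Every smooth path in $\cJ$ with endpoints in $\cJ_*$ can be approximated by smooth paths in $\Jisol$ with the same endpoints.
  \end{enumerate}
\end{prop}

\subsection{Contributions of admissible clusters}

A cluster $(\cU,J,C)$ is \textbf{admissible} if $J\in\Jisol$ and every connected, embedded $J$--holomorphic curve in $\cU$ is admissible.
The following is a version of the cluster isotopy theorem of \cite{IP,DIW} which keeps track of the cores that appear.

\begin{prop}
  \label{Prop_AdmissibleClusters}
  The contribution of every admissible cluster lies in $\cG$.
\end{prop}

\begin{proof}
  Denote by $A$ and $g$ the class and the genus of the core.
  By induction on $\lfloor\Lambda/\omega(A)\rfloor$, we may assume the assertion for all admissible clusters whose core represents $dA$ with $d\geq2$.
  By Theorem~\ref{Thm_Heredity}, the admissible pairs form an open subset of $\cM_{A,g}$.
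  Denote by $\cN$ the path component of this subset which contains the given core.

  \smallskip\noindent
  \emph{Step 1: A conservation law.}
  Let $p=(J,C)\in\cN$ with $J\in\Jisol$.
  By Theorem~\ref{Thm_Heredity} and Proposition~\ref{Prop_Clusters}~(1), $C$ is the core of arbitrarily small admissible clusters $(\cU,J,C)$.
  Two admissible clusters with this core contain a common smaller one.
  By Proposition~\ref{Prop_Clusters}~(3), each differs from it by finitely many admissible clusters whose cores represent $dA$ with $d\geq2$.
  By the induction hypothesis,
  \begin{equation*}
    \Phi(p)\coloneqq\GW_\Lambda(\cU,J)\bmod\cG
  \end{equation*}
  is independent of the admissible cluster.
  We have to prove that $\Phi=0$.

  Let $\cU$ be small and let $J'\in\Jisol$ be close to $J$.
  Partition the $J'$--holomorphic cycles in $\cU$ into clusters.
  By Theorem~\ref{Thm_Heredity}, these are admissible.
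  Every curve of class $A$ in $\cU$ is the core of exactly one of them, and the other clusters contribute elements of $\cG$.
  Hence, by Proposition~\ref{Prop_Clusters}~(2),
  \begin{equation}
    \label{Eq_Conservation}
    \Phi(p)=\sum\nolimits_{p'}\Phi(p'),
  \end{equation}
  where $p'$ runs through the points of $\pi^{-1}(J')$ near $p$.

  \smallskip\noindent
  \emph{Step 2: $\Phi$ is constant on every chamber, that is: on every path component of $\cN\setminus\cW$.}
  By \eqref{Eq_Conservation} and the density of $\cJ_*$, it suffices to compare two points over $\cJ_*$.
  Join them by a path in the chamber.
  Approximate its projection by a path in $\Jisol$ with the same endpoints.
  Since $\pi$ is a local diffeomorphism on the chamber, the new path lifts to a path between the same two points.
  By \eqref{Eq_Conservation}, $\Phi$ is locally constant along the lift.

  \smallskip\noindent
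  \emph{Step 3: The values of $\Phi$ on the two sides of $\cF$ differ by a sign.}
  Let $p\in\cF\cap\cN$.
  Choose a short path in $\cJ$ which is transverse to $\pi$ at $p$, and perturb it to a path $(J_t)$ in $\Jisol$.
  The moduli space over $(J_t)$ still contains an arc which crosses $\cF$ at a point $p_0$ near $p$, say at $t=0$.
  By Proposition~\ref{Prop_Walls}~(2), for small $t$ of one sign there is no point of $\pi^{-1}(J_t)$ near $p_0$.
  For small $t$ of the other sign there are two points $p_\pm$, one on each side of $\cF$.
  By \eqref{Eq_Conservation}, $\Phi(p_+)+\Phi(p_-)=\Phi(p_0)=0$.

  \smallskip\noindent
  \emph{Step 4: $\Phi$ vanishes.}
  By Theorem~\ref{Thm_Isotopy}, $\cN$ contains a point $(J_1,C)$ whose normal operator is a model operator of type $(2g-2,0)$ with $g\geq1$, or of type $(-1,-1)$.
  By admissibility, $g-1<\phi(A)$.
  By Proposition~\ref{Prop_Model}, Lemma~\ref{Lem_ModelBound}, and Proposition~\ref{Prop_Clusters}~(1), $C$ is the core of an arbitrarily small cluster $(\cU,J_1,C)$ with contribution in $\cG$.
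  For $J'\in\cJ_*$ close to $J_1$, the cluster $(\cU,J',C')$ of Proposition~\ref{Prop_Clusters}~(2) is admissible and has the same contribution.
  Therefore, $\Phi$ vanishes on one chamber.

  By Proposition~\ref{Prop_Walls}~(1), any two chambers are joined by a path in $\cN$ which meets $\cW$ only in finitely many transverse crossings of $\cF$.
  By Steps 2 and 3, $\Phi$ vanishes on all chambers.
  By \eqref{Eq_Conservation} with $J'\in\cJ_*$, it vanishes wherever it is defined.
\end{proof}

\subsection{Conclusion of the proof of the Castelnuovo bound}

\begin{proof}[Proof of Theorem~\ref{Thm_Main}]
  Choose $J\in\cJ_*$ in the open set of Proposition~\ref{Prop_Initial}.
  By Proposition~\ref{Prop_Clusters}~(3), $\GW_\Lambda$ is a finite sum of contributions of admissible clusters.
  By Proposition~\ref{Prop_AdmissibleClusters}, $\GW_\Lambda\in\cG$.
  Since $\Lambda$ is arbitrary, the coefficient $F_A$ of $q^A$ in \eqref{Eq_GV} satisfies $\deg F_A\leq\phi(A)$ for every $A\in\Gamma$.
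  Moreover, $F_A=0$ if $\ell(A)\leq1$, because admissible curves have $\ell>1$.

  Set
  \begin{equation*}
    f_A(Q)\coloneqq\sum_g\BPS_{A,g}\,(2-Q-Q^{-1})^{g-1}.
  \end{equation*}
  This sum is finite by \cite{DIW}.
  If $f_A\neq0$, then $\deg f_A=\gamma_A-1$.
  Formula \eqref{Eq_GV} says that
  \begin{equation}
    \label{Eq_Inversion}
    F_A(Q)=f_A(Q)+\sum_{\substack{kB=A\\k\geq2}}\frac1kf_B(Q^k).
  \end{equation}
  We have $k\phi(B)\leq\phi(kB)$.
  By induction on the divisibility of $A$ modulo torsion, $\deg f_A\leq\phi(A)$, and $f_A=0$ if $\ell(A)\leq1$.
  Therefore, $\BPS_{A,g}\neq0$ implies $\ell(A)>1$ and $g\leq(\ell(A)-1)^2$; that is: $\omega(A)\geq(1+\sqrt g)\,\epsilon$.
  It remains to let $\epsilon$ tend to $\epsilon(X,\omega)$.
\end{proof}

\begin{remark}
  The same bound holds for the coefficients $e_{A,g}$ in the expansion $\GW=\sum e_{A,g}G_g(q^A,t)$ of \cite{IP} and \cite[\S3.5]{DIW}.
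  Indeed, $G_g$ is the series in Proposition~\ref{Prop_Model} with $k_1=k_2=g-1$, and its coefficient of $q$ is $(2-Q-Q^{-1})^{g-1}$.
  The estimate in Lemma~\ref{Lem_ModelBound} controls its other coefficients, so the above induction applies.
\end{remark}

\section{The proof of optimality}
\label{Sec_Sharp}

This section proves Theorem~\ref{Thm_Sharp}.
Fix $\delta>0$.
Let $C=S^2\subset\R^3$, with the $\SO(3)$--invariant area form $\vol$ of total area one.
Equip
\begin{equation*}
  L_1\coloneqq TC\cong\cO(2)
  \quad\text{and}\quad
  L_2\coloneqq K_C^2\cong\cO(-4)
\end{equation*}
with invariant metrics.
Set $N\coloneqq L_1\oplus L_2$ and $V\coloneqq TC\oplus N$.
Denote by $J_\tau$ the almost complex structure on the total space of $N$ determined by the model operator $\fd_\tau$.
The linearized operator of the zero section is $\delbar\oplus\fd_\tau$.

Since $\mumax(V)=2$, Lemma~\ref{Lem_Bounded}~(3) and averaging provide an invariant connection form $\alpha_V$ on the sphere bundle of $V$ such that $\rd\alpha_V+2(1+\delta)\vol$ tames the complex structure of $\PP(V)$.
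Fix $\tau>0$ so small that this form also shows that $\delbar\oplus\fd_\tau$ is $(1+\delta)$--bounded.

\subsection{Construction of the manifold}

\begin{prop}
  \label{Prop_Closed}
  There are a closed $6$--manifold $X$, an almost complex structure $J$, and closed $2$--forms $\omega_0,\omega_1$ on $X$ such that:
  \begin{enumerate}
  \item $(X,J)$ contains a neighborhood of the zero section $C$ of $(N,J_\tau)$, on which $\omega_1$ is the pull-back of $\vol$.
  \item $\omega_0(v,Jv)\geq0$ for every $v\in TX$, with equality exactly if $v=0$ or $v\in TC$.
  \end{enumerate}
\end{prop}

\begin{proof}
  Denote by $s=(s_1,s_2)$ the tautological section over $N$.
  Define $1$--forms on $N$ by $\beta_1\coloneqq\frac12\langle is,\nabla s\rangle$ and $\beta_2\coloneqq\operatorname{Re}(s_1s_2)$.
  Let $v\in TN$ have horizontal part $\xi$ and vertical part $\eta$, and set $|\xi|^2\coloneqq\vol(\xi,j\xi)$.
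  By \eqref{Eq_Stokes}, $\rd\beta_2(v,J_\tau v)=\tau|s|^2|\xi|^2$.
  Moreover, $\rd\beta_1(v,J_\tau v)\geq\frac12|\eta|^2-c|s|^2|\xi|^2$ for a constant $c$.
  Hence, for $M\gg1$,
  \begin{equation*}
    \omega_0\coloneqq\rd(\beta_1+M\beta_2)
  \end{equation*}
  satisfies (2) on $N$.
  In particular, it is symplectic on $N\setminus C$.

  The manifold $X$ is obtained by symplectic cutting \cite{Lerman}, using the norm of a moment map as in \cite{Woodward}.
  The form $\beta_1+M\beta_2$ is invariant under $\SO(3)\times S^1$, where $e^{i\psi}\in S^1$ acts by $(e^{i\psi}s_1,e^{-i\psi}s_2)$.
  Evaluating it on the generating vector fields gives moment maps $\mu\colon N\to\R^3$ and $h_2\colon N\to\R$.
  The rotation by $\varphi$ about $p\in S^2$ acts on the fiber $N_p$ by $(e^{i\varphi}s_1,e^{-2i\varphi}s_2)$.
  The rotations about the axes perpendicular to $p$ generate vectors which are horizontal along $N_p$.
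  Thus, with $a\coloneqq\frac12|s_1|^2$ and $b\coloneqq\frac12|s_2|^2$, on $N_p$
  \begin{equation*}
    h_2=a-b
    \quad\text{and}\quad
    \mu=(a-2b)p+\mu^\perp
    \quad\text{with}\quad
    \mu^\perp\perp p \text{ and } |\mu^\perp|^2=M'ab.
  \end{equation*}
  Here $M'$ is a positive multiple of $M^2$, and we may assume that $M'\geq4$.
  Then $h_1\coloneqq|\mu|$ satisfies $h_1^2\geq a^2+4b^2$.
  So it is proper and vanishes only on $C$.

  On $N\setminus C$ the Hamiltonian flow of $h_1$ rotates each point about the axis $\mu/|\mu|$.
  Hence $(h_1,h_2)$ generates an action of $T^2$, with coordinates $(\varphi,\psi)$.
  Its stabilizers are as follows.
  \begin{itemize}
  \item Where $s_1s_2\neq0$, the action is free.
  \item Where $s_2=0$, we have $h_1=h_2$ and the stabilizer is $\{\psi=-\varphi\}$.
  \item Where $s_1=0$, we have $h_1=-2h_2$ and the stabilizer is $\{\psi=2\varphi\}$.
  \end{itemize}
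  Consider the compact, connected set $\{h_1\leq3,\ h_2\geq-1\}$.
  On its face $h_1=3$ we have $s_1\neq0$, so the first circle acts freely.
  The second circle acts freely on the face $h_2=-1$.
  On the intersection of the faces, $s_1s_2\neq0$, so $T^2$ acts freely.
  Cutting along both faces therefore produces a smooth closed manifold $X$.
  It contains a neighborhood of $C$ and carries a closed form $\omega_0$ which is symplectic on $X\setminus C$.
  Extend $J_\tau$ from a neighborhood of $C$ to a $J$ which is tamed by $\omega_0$ on $X\setminus C$.

  The form $\omega_0+u\,\vol$ on $N$ is also invariant, and its moment map is obtained by adding a constant multiple of $up$ to $\mu$.
  For small $u$ the same cuts can be made.
  They produce a smooth family of closed manifolds $X_u$ with closed $2$--forms, all containing a fixed neighborhood of $C$.
  For one small $u>0$, identify $X_u$ with $X$ by a diffeomorphism which is the identity near $C$.
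  The difference of the two closed forms, divided by $u$, is the desired $\omega_1$.
\end{proof}

For $T\gg1$ the form
\begin{equation*}
  \omega\coloneqq\omega_1+T\omega_0
\end{equation*}
tames $J$ and, therefore, is symplectic.
The class $A\coloneqq[C]$ satisfies $\omega(A)=1$, $\omega_0(A)=0$, and $c_1(A)=2+2-4=0$.

\subsection{The BPS invariants}

\begin{prop}
  \label{Prop_ExampleBPS}
  For every $k\in\N$, $\gamma_{kA}=(k-1)^2$ and $\BPS_{kA,(k-1)^2}=\pm1$.
\end{prop}

\begin{proof}
  By Proposition~\ref{Prop_Closed}~(2), every non-constant stable map on whose class $[\omega_0]$ vanishes is a cover of $C$.
  Hence the part of \eqref{Eq_GV} indexed by such classes is $\GW(C,J)$.
  It is given by Proposition~\ref{Prop_Model} with $g=0$ and $(k_1,k_2)=(2,-4)$.
  The degree \eqref{Eq_Degree} is $-k+2a(\lambda)-4b(\lambda)$.
  It is at most $k^2-2k$, with equality only for $\lambda=(k)$.
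  Therefore, $Z_k$ has leading term $\pm Q^{k^2-2k}$.
  The function $k\mapsto k^2-2k$ is strictly superadditive.
  Consequently, neither taking the logarithm nor solving \eqref{Eq_Inversion} changes the leading term.
  Thus $f_{kA}$ has leading term $\pm Q^{k^2-2k}$.
\end{proof}

For example, $f_{2A}=1-2(2-Q-Q^{-1})^{-1}$.
The series of these local curves have been studied in the physics literature; see, e.g., \cite{CGMPS}.

\subsection{The Seshadri constant}

The following, together with Proposition~\ref{Prop_ExampleBPS}, proves Theorem~\ref{Thm_Sharp}.

\begin{prop}
  For $T\gg1$, $\epsilon(X,\omega)\geq1/(1+\delta)$.
\end{prop}

\begin{proof}
  Set $\varpi\coloneqq(1+\delta)\omega_1$.
  It suffices to construct an angular form for which the hypotheses of Lemma~\ref{Lem_Add} hold with $K=\hY$.

  \smallskip\noindent
  \emph{Step 1: Construction near $C\times C$.}
  The diagonal of $C\times C$ is the zero set of an invariant section of $\cO(1,1)$.
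  This section and the invariant Chern connection define an invariant angular form $\alpha'$ on $\hS$ with $\rd\alpha'=-\vol^\oplus$.
  Let $\alpha''$ be the invariant angular form on $\hS$ obtained by applying Proposition~\ref{Prop_Reference} to $C$.
  Set $\alpha_C\coloneqq(1-\kappa)\alpha'+\kappa\alpha''$.
  For $0<\kappa\ll\delta$,
  \begin{equation*}
    (1+\delta)\vol^\oplus+\rd\alpha_C=(\delta+\kappa)\vol^\oplus+\kappa\,\rd\alpha''
  \end{equation*}
  is positive on $\hS$.

  There is only one invariant connection form on $SC$.
  Hence $\alpha_C$ and $\alpha_V$ agree on $SC=\hS\cap SX$.
  Since $\hS$ is transverse to $SX$, there is a $J$--angular form $\alpha$ on $\hY$ which restricts to $\alpha_C$ on $\hS$ and to $\alpha_V$ on $SX|_C$.
  Condition (b) holds along $SC$.
  Choose a smooth function $\psi\geq0$ on $\hY$ with zero set $\hS$.
  Replacing $\alpha$ by $(1+T'\psi r)\alpha$ with $T'\gg1$ achieves (b) along $SX$ without changing these restrictions.

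  The preimage of $C\times C$ in $\hY$ is $\hS\cup SX|_C$.
  At its interior points the null vectors of $\omega_0^\oplus$ are the vectors tangent to $C\times C$.
  At its boundary points they are the $(\xi,\eta)$ with $\xi\in TC$.
  By the choice of $\alpha_C$, $\alpha_V$, and $\tau$, Lemma~\ref{Lem_Add} applies to this compact set.
  By Lemma~\ref{Lem_Open}, there are a $T_0$ and a neighborhood $U$ of $C$ such that $\varpi^\oplus+T_0\omega_0^\oplus+\rd\alpha$ is positive over $U\times U$.

  \smallskip\noindent
  \emph{Step 2: Globalization.}
  Choose $\chi\in C^\infty(X,[0,1])$ supported in $U$ and equal to one near $C$.
  Let $\alpha_\rho$ be as in Proposition~\ref{Prop_Reference} for some symplectic form taming $J$, with $\rho$ less than the distance from $C$ to $\{\chi<1\}$.
  Set
  \begin{equation*}
    \widetilde\alpha\coloneqq\chi(x)\chi(y)\,\alpha+\bigl(1-\chi(x)\chi(y)\bigr)\,\alpha_\rho.
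  \end{equation*}
  This form is angular and agrees with $\alpha$ near the preimage of $C\times C$.
  The remaining non-zero null vectors of $\omega_0^\oplus$ are of two kinds.

  The first kind are the vectors tangent to $C\times\{y\}$, or to $\{y\}\times C$, with $y\notin C$.
  On such a curve $\widetilde\alpha=\chi(y)\alpha$, by the choice of $\rho$.
  So $\varpi^\oplus+\rd\widetilde\alpha$ restricts to $\varpi$ if $y\notin U$.
  Otherwise it restricts to a convex combination of $\varpi$ and $\varpi+\rd\alpha$, both of which are positive on this curve.

  The second kind are the vectors $(0,\eta)$ at boundary points over $x\notin C$.
  The function $\chi(x)\chi(y)$ is constant on the fibers of $SX$.
  So on these vectors $\rd\widetilde\alpha$ is a convex combination of $\rd\alpha$ and $\rd\alpha_\rho$.
  The inequality (a) holds for the latter everywhere and for the former over $U$.
  The same argument gives (b), because $\alpha(\zeta)=\alpha_\rho(\zeta)$ along $SX$.

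  By Lemma~\ref{Lem_Add}, $(1+\delta)\,\omega^\oplus+\rd\widetilde\alpha$ is positive on $\hY$ for $T\gg1$.
\end{proof}

\end{document}
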